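\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A Linear Time Approximation Algorithm for Nonnegative Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deciding whether an $m\times n$ matrix has nonnegative rank at most $r$ can be done in time $(mn)^{O(r^2)}$, and under the Exponential Time Hypothesis the exponent has to grow with $r$. We show that this obstacle disappears if the inner-dimension may be squared. We give an algorithm that runs in \emph{linear} time for every fixed $r$, and either proves that the nonnegative rank exceeds $r$ or finds an \emph{exact} nonnegative factorization of inner-dimension $O(r^2)$.

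The method tolerates arbitrary noise. For any real matrix we find, in time $2^{\poly(r/\epsilon)}\poly(m,n)$, a nonnegative factorization of inner-dimension $O(r^2/\epsilon^4)$ whose Frobenius error is at most $1+\epsilon$ times the best error achievable with inner-dimension $r$.

We also show that nonnegative rank is, up to a polynomial, a local parameter: every matrix of nonnegative rank $R$ has a submatrix with $O(R)$ rows and columns and nonnegative rank $\Omega(R^{1/3})$. A polynomial relation holds for positive semidefinite rank as well. Moitra showed that some loss is unavoidable here, and the previous bound, due to Hrube\v{s}, deteriorates with the size of the matrix.

Our main tool is a way to glue together factorizations that each miss a few rows and columns, using a pair of nonnegative erasure codes whose codewords all have the same inner product.
\end{abstract}

\section{Introduction}

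\subsection{Background}

Let $M$ be an $m\times n$ matrix with nonnegative entries. A nonnegative factorization of inner-dimension $r$ is an equation $M=AW$ in which $A$ is $m\times r$, $W$ is $r\times n$ and both are nonnegative. The smallest such $r$ is the nonnegative rank, $\rank^+(M)$.

In machine learning, such a factorization explains each column of a data matrix as a mixture of $r$ components. Here $r$ is small, $m$ and $n$ are huge, and the data is noisy, so one asks only that $\|M-AW\|_F$ be small. In combinatorial optimization, the nonnegative rank of the slack matrix of a polytope is the size of the smallest linear program that expresses it \cite{Yan}. Positive semidefinite rank plays the same role for semidefinite programs \cite{FMPTW,GPT}.

Computing the nonnegative rank is NP-hard \cite{Vav}. Arora, Ge, Kannan and Moitra \cite{AGKM} gave a polynomial time algorithm for each fixed $r$, and Moitra \cite{Moi} improved the running time to $(2^rmn)^{O(r^2)}$ by writing the problem as a system of polynomial inequalities in $O(r^2)$ variables. Under the Exponential Time Hypothesis (ETH), time $(mn)^{o(r)}$ is impossible \cite{AGKM}. For noisy inputs, if some factorization has error $\epsilon\|M\|_F$ then an algorithm in \cite{AGKM} achieves error $O(\epsilon^{1/2}r^{1/4})\|M\|_F$ in time $2^{\poly(r\log(1/\epsilon))}\poly(m,n)$. This can exceed the optimal error by an unbounded factor.

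\subsection{Few Variables, Many Inequalities}

The system in \cite{Moi} has few variables, but it has inequalities for every row and column. That is why $mn$ is the base of the exponential. We would like to remove it from there.

\begin{question*}
If $\rank^+(M)\le r$, can we find a factorization whose inner-dimension depends only on $r$, in time $f(r)\,\poly(m,n)$?
\end{question*}

For linear programs in few variables, one can sample the constraints \cite{Cla}. This works because an infeasible system has a small infeasible subsystem. So we are led to the second problem studied in \cite{Moi}:

\begin{question*}
If all small submatrices of $M$ have small nonnegative rank, must $M$ have small nonnegative rank?
\end{question*}

For every $r$ and $s$, Moitra constructed a matrix of nonnegative rank at least $4r$ in which any $s$ rows have nonnegative rank at most $3r$. He asked which matrices do admit small certificates. The closest earlier work to ours is by Hrube\v{s} \cite{Hru}, who proved that a matrix of nonnegative rank $R$ has a submatrix with at most $R^3$ rows and columns and nonnegative rank $\Omega(R/(\log m\log n))$. This says nothing when $R$ is fixed and the matrix grows, which is the regime of the first question. For instance, it leaves open whether there are matrices of arbitrarily large nonnegative rank in which every submatrix of some large fixed size has nonnegative rank at most ten.

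\subsection{Our Results}

The answer to both questions is yes. Let $L$ be the maximum bit length of an entry of $M$.

\begin{thmA}
There is a randomized algorithm that, given a nonnegative rational matrix $M$ and an integer $r$, outputs either
\begin{enumerate}
\item a submatrix with $2^{O(r)}$ rows and columns whose nonnegative rank exceeds $r$, or
\item an exact nonnegative factorization of $M$ of inner-dimension $O(r\cdot\rank(M))\le O(r^2)$.
\end{enumerate}
Its expected running time is $mn\cdot\poly(r,L)+2^{O(r^3)}(m+n)\cdot\poly(L,\log mn)$.
\end{thmA}

The entries of the factors are real algebraic numbers, as in \cite{Moi}. To our knowledge, no algorithm with running time $f(r)\,\poly(m,n,L)$ was known to achieve inner-dimension $g(r)$, for any functions $f$ and $g$. We also obtain a tradeoff that contains the running time of \cite{Moi} at one end: inner-dimension $O(cr)$ can be achieved with exponent $O(1+r^2/c)$ (Corollary~\ref{cor:trade}).

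Our second result makes no assumption on $M$. Let $\OPT$ be the minimum of $\|M-AW\|_F$ over nonnegative $A,W$ of inner-dimension $r$.

\begin{thmB}
Given any real matrix $M$, an integer $r$ and $\epsilon\in(0,1)$, a randomized algorithm finds, with probability at least $2/3$, nonnegative matrices $A$ and $W$ of inner-dimension $O(r^2/\epsilon^4)$ such that
$$\|M-AW\|_F\le(1+\epsilon)\,\OPT .$$
It uses one singular value decomposition and $2^{\poly(r/\epsilon)}\poly(m,n)$ operations on real numbers.
\end{thmB}

The operations are arithmetic, comparisons and extracting a real root of a univariate polynomial. With inner-dimension $r$, \emph{any} multiplicative guarantee on the error would decide whether $\rank^+(M)\le r$. So the inner-dimension has to be relaxed.

\begin{thmC}
Every nonnegative $m\times n$ matrix of nonnegative rank $R$ has
\begin{enumerate}
\item a submatrix with $O(R)$ rows and columns and nonnegative rank $\Omega(R^{1/3})$,
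\item a submatrix with $2^{O(\sqrt R)}$ rows and columns and nonnegative rank $\Omega(R^{1/2})$, and
\item a submatrix with $O(R^3)$ rows and columns and nonnegative rank $\Omega(R/\log(m+n))$.
\end{enumerate}
Every matrix of positive semidefinite rank $R$ has a submatrix with $\poly(R)$ rows and columns and positive semidefinite rank $\Omega(R^{c})$, where $c>0$ is an absolute constant.
\end{thmC}

So if a polynomial loss is acceptable, then \emph{every} matrix has a small certificate. We do not determine the optimal loss. Under ETH, Theorem A cannot hold with inner-dimension $r+o(r)$ (Claim~\ref{claim:hard}), but we cannot rule out $O(r)$.

\medskip

The proofs have three steps. First, a factorization of a small random submatrix extends to all but a $\delta$ fraction of the rows and columns. We then reweight, to get a list of partial factorizations in which every row and column is rarely missed. This step uses $\epsilon$-nets \cite{HW} and the doubling method of Clarkson \cite{Cla} and Br\"onnimann and Goodrich \cite{BG}. Hrube\v{s} \cite{Hru} also passes from small submatrices to large ones by counting sign patterns.

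The second step is to glue. Partial factorizations cannot simply be added, since different entries would be counted different numbers of times. Instead, each row and each column assigns nonnegative weights to the partial factorizations, with weight zero on those that miss it. We need the inner product of a row's weights with a column's weights to be the same for all pairs. We get this from two orthogonal subspaces, each of which can absorb a constant fraction of erasures. The construction is in the spirit of Kashin's splitting \cite{Kas} and of neighborly polytopes \cite{DT}.

Third, we shorten the list. Random sampling leaves $O(\log mn)$ members, as in Newman's theorem on public coins \cite{New}. But the columns lie in a space of dimension $d=\rank(M)$, and each partial factorization extends to a \emph{polyhedron} in that space with $2^{O(r)}$ facets. If $\delta$ is small enough to beat the number of facets then $O(d)$ members suffice, however large $M$ is. Dual VC-dimension is used in a similar way in \cite{MY}.

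\section{Approximating the Nonnegative Rank}

We write $M^U_V$ for the submatrix with rows $U$ and columns $V$. A \textbf{line} is a row or a column. Throughout this section $M$ is nonnegative and has rank $d$ with $1\le d\le r$. Fix a real factorization $M=YX$ of inner-dimension $d$. Let $y_i$ be the rows of $Y$ and $x_j$ the columns of $X$.

We use four standard facts.

\begin{description}
\item[(F1)] If $p\ge v$, then $p$ real polynomials of degree at most $D$ in $v$ variables realize at most $(O(Dp/v))^v$ sign patterns \cite{War,PR}.
\item[(F2)] If a set system has VC-dimension $v$, then with probability at least $1/2$ a sample of size $O(\frac v\delta\log\frac2\delta)$ meets every set of measure greater than $\delta$ \cite{HW,Mat}.
\item[(F3)] Given $p$ polynomials of degree at most $D$ in $v$ variables, one can find an algebraic point realizing each of their sign patterns in time $(pD)^{O(v)}$, times a polynomial in the bit length. Each point has degree $D^{O(v)}$ \cite{BPR}.
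\item[(F4)] Let $B$ have $O(r)$ rows and $r$ columns. Whether $Bz\ge b$ has a solution depends only on the signs of the $2^{O(r)}$ minors of $(B\mid b)$. For fixed $B$, it is equivalent to $2^{O(r)}$ linear inequalities in $b$.
\end{description}
Fact (F4) is Farkas' Lemma, with the extreme rays of $\{u\ge0: uB=0\}$ written out by Cramer's Rule.

\subsection{Frames (A Normal Form)}

We need a description of a factorization that makes sense for lines we have not yet seen.

\begin{definition}
A \textbf{frame} is a pair $(Q,P)$ of real matrices of dimensions $(d+r)\times r$ and $r\times(d+r)$. It is \textbf{exact} if $QP=I_d\oplus 0_r$. It \textbf{covers} column $j$ if $P(x_j,e)\ge0$ for some $e\in\R^r$, and it covers row $i$ if $(y_i,f)Q\ge0$ for some $f\in\R^r$. We call such vectors $e$ and $f$ \textbf{extensions}.
\end{definition}

A frame has $O(r^2)$ entries. The point of the definition is that no constraint involves a row and a column together.

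\begin{lemma}\label{lem:frame}
If an exact frame covers the rows in $U$ and the columns in $V$, then $\rank^+(M^U_V)\le r$. The converse holds whenever $M^U_V$ has rank $d$.
\end{lemma}

\begin{proof}
Choose extensions $f_i$ and $e_j$. The vectors $(y_i,f_i)Q$ and $P(x_j,e_j)$ are nonnegative, and by exactness their product is $y_ix_j=M_{ij}$.

Conversely, let $M^U_V=AW$ be a nonnegative factorization of inner-dimension $r$. The rows of $X_V$ are linearly independent. Append at most $r$ further rows to get a matrix $\tilde X$ whose rows are independent and span the rows of $W$, and write $W=P\tilde X$. In the same way, extend $Y^U$ to $\tilde Y$ and write $A=\tilde YQ$. Then $\tilde Y(QP-I_d\oplus0)\tilde X=0$, so $QP=I_d\oplus0$ by independence. Pad $P$ with zero columns and $Q$ with zero rows. The appended coordinates are the required extensions.
\end{proof}

\subsection{Few Lines Determine a Frame}

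\begin{lemma}\label{lem:net}
Let $\mu$ be a distribution on lines, and sample $s=O(\frac{r^3}{\delta}\log\frac2\delta)$ lines from it. With probability at least $1/2$, every frame that covers the sample covers a set of lines of measure at least $1-\delta$.
\end{lemma}

\begin{proof}
By (F4), whether a frame covers a given line depends on the signs of $2^{O(r)}$ polynomials of degree $O(r)$ in the entries of the frame. If the sets of uncovered lines shatter $v$ lines, then (F1) gives $2^v\le(v2^{O(r)})^{O(r^2)}$. Hence $v=O(r^3)$, and (F2) applies.
\end{proof}

\begin{lemma}\label{lem:one}
Given $\mu$ and $\delta\le1/2$, we can find either an exact frame that covers lines of measure at least $1-\delta$, or a submatrix with at most $s+d$ rows and columns whose nonnegative rank exceeds $r$. For rational $M$ the expected time is $(2^r/\delta)^{O(r^2)}(m+n)$, times a polynomial in the bit lengths.
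\end{lemma}

\begin{proof}
Sample $s$ lines and add the lines of a fixed nonsingular $d\times d$ submatrix. Use (F3) and (F4) to search for an exact frame covering all of these. If there is none, Lemma~\ref{lem:frame} says that they form the required submatrix. Otherwise test every line against the frame that was found, and start again if the uncovered lines have measure greater than $\delta$. By Lemma~\ref{lem:net}, the expected number of attempts is at most two.
\end{proof}

Next we pass from most lines to every line. We state this step abstractly, since it will be used again in Section~\ref{sec:noise}.

\begin{lemma}\label{lem:boost}
Suppose a procedure, given any distribution on lines, returns a set of lines of measure at most $\delta$. With $T=\lceil\delta^{-1}\log_2(m+n)\rceil$ calls, we can ensure that each line belongs to at most $3\delta T$ of the returned sets.
\end{lemma}

\begin{proof}
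Start with weight one on each line. In each round, call the procedure on the normalized weights and double the weights of the returned lines. A line that is returned $t$ times satisfies $2^t\le(m+n)(1+\delta)^T\le2^{3\delta T}$.
\end{proof}

\subsection{Gluing Partial Factorizations}

The next lemma supplies the two erasure codes. Let $\one$ be the all-ones vector.

\begin{lemma}\label{lem:code}
There is a constant $c_0\in(0,1)$ such that the following holds for all $N$ and all $\eta\in(0,1]$. To each $S\subset[N]$ with $|S|\le c_0\eta^2N$ we can assign vectors $a^S,b^S\in[0,1+\eta]^N$, both zero on $S$, so that
$$\langle a^S,b^{S'}\rangle=N\qquad\mbox{for all such }S\mbox{ and }S'.$$
\end{lemma}

\begin{proof}
If $c_0N<1$ then $S$ is empty and we use $\one$. So we may assume that $N$ is large. Let $\calC$ be a uniformly random subspace of $\one^\perp$ of dimension $\lfloor(N-1)/2\rfloor$, and let $\calC'$ be its orthogonal complement in $\one^\perp$. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto them. Set $q=\lfloor c_1N\rfloor$ for a small constant $c_1$. We claim that with probability at least $1/2$,
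\begin{equation}\label{eq:rip}
\|\Pi v\|_2\ge\tfrac12\|v\|_2\quad\mbox{and}\quad\|\Pi'v\|_2\ge\tfrac12\|v\|_2\quad\mbox{whenever $v$ has at most $q$ nonzero entries.}
\end{equation}
If $v$ is such a vector of unit length, its component in $\one^\perp$ has squared length at least $1-c_1$. By concentration on the sphere, both projections have length at least $0.6$ except with probability $e^{-\Omega(N)}$. These vectors have a $0.1$-net of size $\binom Nq30^q$. For small $c_1$, a union bound gives \eqref{eq:rip}. Fix subspaces for which it holds.

Let $z\perp\calC$, and let $z'$ keep the $q$ entries of $z$ of largest absolute value. The other entries have absolute value at most $\|z\|_1/q$, so
$$\tfrac12\|z'\|_2\le\|\Pi z'\|_2=\|\Pi(z-z')\|_2\le\|z-z'\|_2\le\|z\|_1/\sqrt q.$$
Therefore $\|z_S\|_1\le\sqrt{|S|}\,\|z'\|_2\le\frac\eta2\|z\|_1$ if $c_0$ is small enough. It follows that
\begin{equation}\label{eq:nsp}
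\|z_S\|_1\le\eta\|z_{\bar S}\|_1\qquad\mbox{for all }z\perp\calC.
\end{equation}
Consider the box of vectors $u$ that equal $-1$ on $S$ and satisfy $|u_t|\le\eta$ elsewhere. If it were disjoint from $\calC$, then some $z\perp\calC$ would have $\langle z,u\rangle>0$ on the entire box. But the minimum of $\langle z,u\rangle$ is $-\sum_{t\in S}z_t-\eta\|z_{\bar S}\|_1$, which is at most zero by \eqref{eq:nsp}. So the box contains some $u\in\calC$, and we set $a^S=\one+u$.

Define $b^S\in\one+\calC'$ in the same way. Since $\one$, $\calC$ and $\calC'$ are mutually orthogonal, $\langle a^S,b^{S'}\rangle=\langle\one,\one\rangle=N$.
\end{proof}

All of these vectors can be constructed in expected time $2^{O(N)}$. The estimates leave room to round $\calC$ to a rational subspace of $\one^\perp$ with $\poly(N)$ bits. We then solve two linear programs for each $S$, and start again if one is infeasible.

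\begin{lemma}[Gluing]\label{lem:glue}
Let $M$ be any real matrix. For $t\in[N]$, let $H_t$ be a matrix with rows $U_t$ and columns $V_t$, given with a nonnegative factorization of inner-dimension $r$. Suppose each line of $M$ is missing from at most $c_0\eta^2N$ of these matrices. Then we can construct nonnegative $A$ and $W$ of inner-dimension $rN$ with
$$\|M-AW\|_F^2\le\frac{(1+\eta)^2}{N}\sum_{t=1}^N\big\|M^{U_t}_{V_t}-H_t\big\|_F^2.$$
\end{lemma}

\begin{proof}
Give row $i$ the vector $a(i)=a^S$ with $S=\{t:i\notin U_t\}$. Give column $j$ the vector $b(j)=b^{S'}$ with $S'=\{t:j\notin V_t\}$. Extend each $H_t$ by zeros, and set
$$H_{ij}=\frac1N\sum_{t=1}^Na(i)_t\,b(j)_t\,(H_t)_{ij}.$$
Each summand arises from $H_t$ by scaling its rows and columns by nonnegative numbers. This gives a nonnegative factorization $H=AW$ of inner-dimension $rN$.

For fixed $i$ and $j$, the weights $a(i)_tb(j)_t/N$ sum to one. They are at most $(1+\eta)^2/N$, and they vanish unless $(i,j)\in U_t\times V_t$. Apply convexity to $(M_{ij}-H_{ij})^2$ and sum over $i$ and $j$.
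\end{proof}

Take $\eta=1$ and use Lemma~\ref{lem:frame}:

\begin{corollary}\label{cor:glue}
Given $N$ exact frames such that each line is uncovered by at most $c_0N$ of them, we can construct a nonnegative factorization of $M$ of inner-dimension $rN$.
\end{corollary}

\subsection{An Algorithm, Take 1}\label{sec:take1}

Here is the algorithm. It has parameters $\delta$ and $N$.

\begin{enumerate}\itemsep0pt
\item Run Gaussian elimination. If it finds a nonsingular $(r+1)\times(r+1)$ submatrix, output that. Otherwise compute $M=YX$.
\item Use Lemmas~\ref{lem:one} and~\ref{lem:boost} to find $T$ exact frames so that each line is uncovered by at most $3\delta T$ of them. If a submatrix of nonnegative rank greater than $r$ turns up, output it.
\item Sample $N$ of these frames, independently and uniformly. Repeat until each line is uncovered by at most $c_0N$ of them.
\item Output the factorization from Corollary~\ref{cor:glue}.
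\end{enumerate}

The output is always correct. What remains is to choose $\delta$ and $N$ so that Step 3 succeeds. By a union bound over the lines, one attempt fails with probability at most
\begin{equation}\label{eq:union}
(m+n)\,2^N(3\delta)^{c_0N}.
\end{equation}

\begin{corollary}\label{cor:trade}
Let $1\le c\le\log_2(m+n)$. In expected time $2^{O(r^3)}(mn)^{O(1+r^2/c)}\poly(L)$, we can either prove that $\rank^+(M)>r$ or find a nonnegative factorization of inner-dimension $O(cr)$.
\end{corollary}

\begin{proof}
Fix a constant $\delta_0$ with $(3\delta_0)^{c_0}\le1/4$. Take $\delta=\delta_0(m+n)^{-1/c}$ and $N=\lceil c/c_0\rceil$. Then \eqref{eq:union} is at most $1/2$, and the running time follows from Lemma~\ref{lem:one}.
\end{proof}

\subsection{An Algorithm, Take 2}\label{sec:take2}

The bound \eqref{eq:union} treats the lines as unrelated. In fact there are few ways in which a point of $\R^d$ can be placed relative to $N$ polyhedra, and so the factor $m+n$ can be removed.

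\begin{definition}
A subset of $\R^k$ has \textbf{complexity} at most $F$ if membership in it is determined by the signs of $p$ polynomials of degree at most $D$, where $pD\le F$.
\end{definition}

\begin{lemma}\label{lem:few}
Let $K_1,\dots,K_T\subset\R^k$ have complexity at most $F$, where $F\ge2$, and let $\alpha\in(0,1)$. Let $Z\subset\R^k$ be a finite set, each point of which lies outside at most $\gamma T$ of these sets. Sample $N$ of the sets, independently and uniformly. In each of the following cases, with suitable absolute constants, the probability that some point of $Z$ lies outside more than $\alpha N$ of the sampled sets is at most $1/20$:
\begin{enumerate}
\item $N=\lceil4k/\alpha\rceil$ and $\gamma\le c_2\alpha^2/F$;
\item $N=\Theta(\frac k\alpha\log\frac F\alpha)$ and $\gamma\le\alpha/16$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use double sampling, with a second sample that is much larger than the first. Let $b\ge8$ be an integer with $\gamma\le\alpha/(2b)$, and draw $(b-1)N$ further sets. If a point $z\in Z$ is bad for the first sample, then by Markov's inequality it lies outside at most $\alpha N$ of the further sets with probability at least $1/2$. So it is enough to bound the probability that some $z$ has both properties, and to double the result.

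Condition on the $bN$ sets drawn, but not on their order. By (F1), the points of $\R^k$ realize at most $(CbNF/k)^k$ membership patterns, for an absolute constant $C$. Fix a pattern that lies outside $u$ of the sets. If it has both properties, then at least $a=\max(\alpha N,u/2)$ of these $u$ sets are among the first $N$. This has probability at most $2^ub^{-a}\le(4/b)^{\alpha N}$. Hence the probability in the lemma is at most
$$2\,(CbNF/k)^k\,(4/b)^{\alpha N}.$$
In the first case take $b=\lceil C'F/\alpha\rceil$ with $C'$ large. Then $CNF/k\le b$, and the bound is at most $2b^{2k}(4/b)^{4k}\le1/20$. In the second case take $b=8$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By (F4), the set of $x\in\R^d$ that have an extension in a given frame is a polyhedron of complexity $F=2^{O(r)}$. The same is true for rows. Apply the first case of Lemma~\ref{lem:few} with $k=d$, $\alpha=c_0$ and $\gamma=3\delta$, once to the columns and once to the rows. It shows that each attempt in Step 3 succeeds with probability at least $9/10$, for
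$$\delta=2^{-O(r)}\qquad\mbox{and}\qquad N=O(d).$$
So the factorization has inner-dimension $O(rd)$. A submatrix output in Step 2 has $2^{O(r)}$ rows and columns.

Step 1 makes at most $r+1$ pivots, so it takes time $mn\cdot\poly(r,L)$, and the entries of $X$ and $Y$ have $\poly(r,L)$ bits. Step 2 makes $T=2^{O(r)}\log(m+n)$ calls to Lemma~\ref{lem:one}, with weights of $O(T)$ bits. In Steps 3 and 4, for each line and each sampled frame we solve a linear system with $r$ inequalities, over a number field of degree $r^{O(r^2)}$. Together, Steps 2 to 4 take expected time $2^{O(r^3)}(m+n)\cdot\poly(L,\log mn)$.
\end{proof}

Some increase in the inner-dimension is necessary.

\begin{claim}\label{claim:hard}
Assume ETH, and let $g(r)=o(r)$. No algorithm with running time $f(r)\,\poly(m,n,L)$ distinguishes $\rank^+(M)\le r$ from $\rank^+(M)>r+g(r)$.
\end{claim}

\begin{proof}
Given $r$, choose $t$ with $g(tr)<t$. Nonnegative rank is additive on block diagonal matrices. So running the algorithm on $t$ diagonal copies of $M$, with parameter $tr$, decides whether $\rank^+(M)\le r$. For each fixed $r$ this takes polynomial time, with an exponent that is independent of $r$. The reduction in \cite{AGKM} rules this out. (For randomized algorithms, use the randomized form of ETH.)
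\end{proof}

\section{Noisy Instances of Nonnegative Matrix Factorization}\label{sec:noise}

Now $M$ is an arbitrary nonzero real matrix. We assume $\epsilon\le1/10$ and obtain error $(1+O(\epsilon))\OPT$. Rescaling $\epsilon$ then gives Theorem B.

Lemma~\ref{lem:glue} already allows for errors. The new difficulty is that the error of a partial factorization cannot be estimated from a sample, because a few lines may account for most of it. We will instead control the error by a quantity that depends on the frame alone, together with a bound on the size of the extensions.

\subsection{Inexact Frames}

Let $k=\min(\rank(M),\,r+\lceil r/\epsilon^2\rceil)$, and truncate the singular value decomposition after $k$ terms:
$$M=Y\Sigma X+E,\qquad Y^TY=XX^T=I_k,\qquad Y^TE=0.$$
Let $\Sigma_r$ be $\Sigma$ with all but its $r$ largest entries set to zero. The optimal matrix has rank at most $r$, so the squares of the singular values after the first $r$ sum to at most $\OPT^2$. Hence
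\begin{equation}\label{eq:svd}
\|E\|_F\le\OPT,\qquad\|\Sigma-\Sigma_r\|_F\le\OPT,\qquad\|E\|\le\epsilon\,\OPT/\sqrt r,
\end{equation}
where $\|\cdot\|$ is the operator norm. We define frames and extensions as before, using these $X$ and $Y$ and with $k$ in place of $d$. We no longer require exactness.

\begin{definition}
The \textbf{cost} of a frame is $\|QP-\Sigma\oplus0\|_F$. The frame is \textbf{bounded} if $\|P\|_F^2$ and $\|Q\|_F^2$ are at most $2r\|M\|_F$.

A \textbf{partial solution} consists of a frame together with extensions for a set $U$ of rows and a set $V$ of columns. Let $\tilde Y$ have rows $(y_i,f_i)$ for $i\in U$ and zero rows elsewhere. Let $\tilde X$ have columns $(x_j,e_j)$ for $j\in V$ and zero columns elsewhere. The \textbf{stretch} of the partial solution is $\max(\|\tilde X\|,\|\tilde Y\|)$.
\end{definition}

A partial solution gives nonnegative factors $\tilde YQ$ and $P\tilde X$ of inner-dimension $r$.

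Fix an optimal pair $A^*,W^*$, scaled so that each column of $A^*$ has the same length as the matching row of $W^*$. Each of the $r$ rank one terms is entry-wise at most $A^*W^*$, and $\|A^*W^*\|_F\le2\|M\|_F$. So $\|A^*\|_F^2$ and $\|W^*\|_F^2$ are at most $2r\|M\|_F$. Extend $X$ and $Y$ as in Lemma~\ref{lem:frame}, this time by orthonormal vectors. We get a bounded frame $(Q^*,P^*)$ and extensions $f_i^*,e_j^*$ for \emph{all} lines, with stretch one, whose factors are $A^*$ and $W^*$. Its cost is
$$\Delta=\|A^*W^*-Y\Sigma X\|_F\le2\,\OPT.$$

\begin{lemma}\label{lem:error}
Suppose a partial solution has cost at most $\Delta$, stretch at most $1+4\epsilon$, and $\sum_{i\notin U}\|y_i\|^2\le\epsilon^2$. Then the product of its factors differs from $M$ on $U\times V$ by at most $(1+O(\epsilon))\OPT$ in Frobenius norm.
\end{lemma}

\begin{proof}
Let $C=QP-\Sigma\oplus0$. On $U\times V$ the difference equals $E-\tilde YC\tilde X$. We first show that these two terms are nearly orthogonal. Write $C=C_1+C_2$, where $C_1=QP-\Sigma_r\oplus0$ and $C_2=(\Sigma_r-\Sigma)\oplus0$.

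The matrix $C_1$ has rank at most $2r$ and Frobenius norm at most $3\,\OPT$. By \eqref{eq:svd},
$$|\langle E,\tilde YC_1\tilde X\rangle|\le\|E\|\cdot\sqrt{2r}\,\|\tilde YC_1\tilde X\|_F=O(\epsilon)\OPT^2.$$
Let $Y'$ and $X'$ be $Y$ and $X$ with the lines outside $U$ and $V$ set to zero. Then $\tilde YC_2\tilde X=Y'(\Sigma_r-\Sigma)X'$. Since $Y^TE=0$ and $\|Y'-Y\|\le\epsilon$,
$$|\langle E,\tilde YC_2\tilde X\rangle|=|\langle E,(Y'-Y)(\Sigma_r-\Sigma)X'\rangle|\le\epsilon\,\OPT^2.$$
We conclude that
\begin{equation}\label{eq:pyth}
\|E-\tilde YC\tilde X\|_F^2=\|E\|_F^2+\|\tilde YC\tilde X\|_F^2\pm O(\epsilon)\OPT^2.
\end{equation}
The optimal solution also satisfies the hypotheses, and for it \eqref{eq:pyth} gives $\|E\|_F^2+\Delta^2\le(1+O(\epsilon))\OPT^2$. For the given partial solution $\|\tilde YC\tilde X\|_F\le(1+4\epsilon)^2\Delta$, and the lemma follows from \eqref{eq:pyth}.
\end{proof}

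\subsection{Finding a Partial Solution}

\begin{lemma}\label{lem:oracle}
Given a distribution $\mu$ on lines and $\delta=2^{-\poly(r/\epsilon)}$, an algorithm with $2^{\poly(r/\epsilon)}\poly(m,n)$ operations either fails, or returns a partial solution of stretch at most $1+3\epsilon$ that omits lines of measure at most $\delta$. With probability at least $1/2$, it returns one of cost at most $\Delta$.
\end{lemma}

\begin{proof}
We describe the constructions for columns. Rows are treated in the same way.

\medskip\noindent\emph{Boxes.} For $h=0,1,\dots,\lceil\log_2\sqrt{m+n}\rceil$, divide the cube $[-2^{-h},2^{-h}]^r$ into closed boxes of side at most $2^{-h}\epsilon/(3r)$. In all there are $(r/\epsilon)^{O(r)}\log(m+n)$ boxes. The \emph{true box} of column $j$ is a box that contains $e_j^*$, taken from the smallest cube that contains $e^*_j$. Its side is at most $\frac\epsilon{3r}\max(2\|e_j^*\|,n^{-1/2})$. Since $\sum_j\|e_j^*\|^2\le r$, the squared diameters of the true boxes sum to at most
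$$r\cdot\frac{\epsilon^2}{9r^2}\cdot(4r+1)\le\epsilon^2.$$
So for any set of columns, any choice of vectors $e_j$ from their true boxes has $\|\tilde X\|\le1+\epsilon$.

\medskip\noindent\emph{Candidate frames.} Say that a frame \emph{accepts} a pair (line, box) if the line has an extension in that box. By (F4), this depends on the signs of $2^{O(r)}$ polynomials of degree $O(r)$ in the $v=2r(k+r)$ entries of the frame. As in Lemma~\ref{lem:net}, the sets of rejected pairs have VC-dimension $\poly(r/\epsilon)$.

Let $\delta'=\epsilon\delta/2$, and sample $2^{\poly(r/\epsilon)}$ lines from $\mu$. Apply (F2) to the pairs (line, true box). With probability at least $1/2$, every frame that accepts the true boxes of the sampled lines accepts the true boxes of a set of lines of measure at least $1-\delta'$. Assume that this happens.

We do not know the true boxes, so we consider all pairs (sampled line, box). Using (F3), list every set of such pairs that is the accepted set of some bounded frame. For each listed set, find a frame of minimum cost among the bounded frames that accept all of its pairs. The minimum is over a compact set, and it can be found within the same bound as in (F3) \cite{BPR}. Call these frames \emph{candidates}. Their number, and the time to find them, is
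$$2^{\poly(r/\epsilon)}(\log(m+n))^{O(v)}\le2^{\poly(r/\epsilon)}(m+n).$$
The accepted set of $(Q^*,P^*)$ is on the list. Its candidate has cost at most $\Delta$, and accepts the true boxes of lines of measure at least $1-\delta'$. Call this the good candidate.

\medskip\noindent\emph{Testing a candidate.} For every line and every box $B$ that is accepted for it, pick an extension in $B$. For column $j$, let $\tilde x_{j,B}$ be $x_j$ with this extension appended. Consider the following constraints on variables $\beta_{\ell,B}\ge0$, one for each accepted pair:
$$\beta_\ell:=\sum_B\beta_{\ell,B}\le1,\qquad\sum_\ell\mu(\ell)\beta_\ell\ge1-\delta',\qquad\sum_{j,B}\beta_{j,B}\,\tilde x_{j,B}\tilde x_{j,B}^T\preceq(1+\epsilon)^2I,$$
together with the analogous matrix inequality for the rows. For the good candidate these are feasible: put weight one on each accepted true box.

This is a semidefinite program with bounded variables and bounded coefficients. If it is feasible, then the ellipsoid method finds a point that satisfies it with $2\delta'$ and $2\epsilon$ in place of $\delta'$ and $\epsilon$. Among the candidates for which we find such a point, take one of least cost. Its cost is at most $\Delta$.

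\medskip\noindent\emph{Rounding.} Keep the lines with $\beta_\ell\ge1-\epsilon$. The others have measure at most $2\delta'/\epsilon=\delta$. For a column that is kept, let $\tilde x_j=\sum_B\beta_{j,B}\tilde x_{j,B}/\beta_j$. Extensions form a convex set, so $P\tilde x_j\ge0$. Also $\tilde x_j\tilde x_j^T\preceq\sum_B\beta_{j,B}\tilde x_{j,B}\tilde x_{j,B}^T/\beta_j$. Hence $\|\tilde X\|^2\le(1+2\epsilon)^2/(1-\epsilon)\le(1+3\epsilon)^2$.
\end{proof}

\subsection{Gluing Partial Solutions}

The lines kept in Lemma~\ref{lem:oracle} do not form a set of low complexity, so Lemma~\ref{lem:few} does not apply directly. To fix this we give each line a budget, and add a line back to a partial solution whenever it has an extension within its budget.

\begin{proof}[Proof of Theorem B]
Set $\alpha=c_0\epsilon^2$ and $N=\lceil4(k+1)/\alpha\rceil=O(r/\epsilon^4)$. Let $\delta=(\epsilon2^{-r})^{C}$ for a large constant $C$.

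Run Lemma~\ref{lem:boost} with the procedure of Lemma~\ref{lem:oracle}. Repeat each call $O(\log T)$ times and keep the answer of least cost. With probability at least $9/10$ we get $T$ partial solutions of cost at most $\Delta$ and stretch at most $1+3\epsilon$, such that each line is omitted by at most $3\delta T$ of them.

Let $e_{t,j}$ be the extension of column $j$ in solution $t$, or zero if the column is omitted. Define its budget $\tau_j\ge0$ by
$$\tau_j^2=\frac1{\sqrt\delta}\cdot\frac1T\sum_{t=1}^T\|e_{t,j}\|^2.$$
The bound on the stretch gives $\sum_j\|e_{t,j}\|^2\le2r$ for each $t$, so $\sum_j\tau_j^2\le2r/\sqrt\delta$. With $(Q_t,P_t)$ the frame of solution $t$, let
$$K_t=\big\{(x,\tau)\in\R^{k+1}\ :\ P_t(x,e)\ge0\mbox{ for some $e$ with }\|e\|_\infty\le\tau\big\}.$$
By (F4) this set has complexity $2^{O(r)}$. By Markov's inequality, $(x_j,\tau_j)$ lies outside at most $(3\delta+\sqrt\delta)T$ of the sets $K_t$. Whenever solution $t$ omits column $j$ but $(x_j,\tau_j)\in K_t$, add the column to that solution, with an extension satisfying $\|e\|_\infty\le\tau_j$. Do the same for the rows.

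Now sample $N$ of the enlarged solutions. By the first case of Lemma~\ref{lem:few}, with probability at least $9/10$ each line is missing from at most $\alpha N$ of them.

It remains to check that the sampled solutions satisfy the hypotheses of Lemma~\ref{lem:error}. For a uniformly random $t$, each column was added with probability at most $3\delta$. So the added columns of $\tilde X$ have expected total squared length at most
$$3\delta\sum_j\big(\|x_j\|^2+r\tau_j^2\big)\le3\delta k+6r^2\sqrt\delta.$$
The same holds for the added rows, and the expectation of $\sum_{i\notin U_t}\|y_i\|^2$ is at most $3\delta k$. If $C$ is large, all three expectations are at most $\epsilon^2/(30N)$. So with probability at least $9/10$, all three quantities are at most $\epsilon^2$ in each of the $N$ sampled solutions. In particular, each of them has stretch at most $1+4\epsilon$.

By Lemma~\ref{lem:error}, each sampled solution has error at most $(1+O(\epsilon))\OPT$ on its own submatrix. Lemma~\ref{lem:glue} with $\eta=\epsilon$ now gives nonnegative factors of inner-dimension $rN=O(r^2/\epsilon^4)$ and error $(1+O(\epsilon))\OPT$. The total probability of failure is at most $3/10$.
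\end{proof}

\section{Small Certificates for Nonnegative Rank}

The algorithm of Section~\ref{sec:take1} is also an existence proof, and as such it applies to every real nonnegative matrix. If no small submatrix has nonnegative rank greater than $r$, then Steps 1 and 2 never stop early. Different choices of $\delta$ trade the size of the submatrices against the bound on $\rank^+(M)$.

\begin{theorem}\label{thm:local}
There is a constant $C$ with the following property. Suppose every submatrix of $M$ with at most $s$ rows and $s$ columns has nonnegative rank at most $r$, and let $d=\rank(M)$.
\begin{enumerate}
\item If $s\ge Cr^3$, then $d\le r$ and $\rank^+(M)\le Cr\cdot\min\big(rd,\ \log_2(m+n)\big)$.
\item If $s\ge2^{Cr}$, then $d\le r$ and $\rank^+(M)\le Crd$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $s>r$, all minors of order $r+1$ vanish and $d\le r$. The second statement follows from the choice of parameters in Section~\ref{sec:take2}.

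For the first, let $\delta$ be a small absolute constant. Then Lemma~\ref{lem:one} involves only submatrices with $O(r^3)$ rows and columns. By \eqref{eq:union}, Step 3 succeeds with $N=O(\log(m+n))$. By the second case of Lemma~\ref{lem:few}, with $k=d$, $\alpha=c_0$ and $F=2^{O(r)}$, it also succeeds with $N=O(rd)$.
\end{proof}

The proof used very little about the nonnegative orthant. The \emph{positive semidefinite rank} of $M$ is the least $r$ for which there are positive semidefinite $r\times r$ matrices $A_i$ and $W_j$ with $M_{ij}=\mathrm{tr}(A_iW_j)$.

\begin{theorem}\label{thm:psd}
There is a polynomial $p$ such that if every submatrix of $M$ with at most $p(r)$ rows and columns has positive semidefinite rank at most $r$, then $M$ has positive semidefinite rank at most $p(r)$.
\end{theorem}

\begin{proof}
Identify the symmetric $r\times r$ matrices isometrically with $\R^\rho$, where $\rho=r(r+1)/2$. The hypothesis gives $d\le\rho$. Define frames with $\rho$ in place of $r$, and replace the conditions $P(x,e)\ge0$ and $(y,f)Q\ge0$ by positive semidefiniteness. The proof of Lemma~\ref{lem:frame} is unchanged. So is the proof of Corollary~\ref{cor:glue}, because positive semidefinite rank is subadditive and does not increase when lines are scaled by nonnegative numbers.

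Only (F4) has to be replaced. A symmetric matrix is positive semidefinite exactly when the $r$ elementary symmetric functions of its eigenvalues are nonnegative, and these are polynomials of degree at most $r$ in its entries. So covering a line is expressed by an existential formula with $\poly(r)$ free and bound variables. By quantifier elimination \cite{BPR}, it is determined by the signs of $2^{\poly(r)}$ polynomials of degree $2^{\poly(r)}$ in the frame and the line.

The VC-dimension in Lemma~\ref{lem:net} is therefore $\poly(r)$. With $\delta$ a small constant, the second case of Lemma~\ref{lem:few} applies with $F=2^{\poly(r)}$ and gives $N=\poly(r)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
We may assume that $R$ is large. Apply Theorem~\ref{thm:local} in the contrapositive. For the first statement use its first part, with $r$ a small constant times $R^{1/3}$. For the second use its second part, with $r$ a small constant times $R^{1/2}$. For the third use its first part, with $r$ a small constant times $R/\log(m+n)$; if this is less than one, a single nonzero entry suffices. The last statement follows in the same way from Theorem~\ref{thm:psd}.
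\end{proof}

For matrices of bounded rank, such as slack matrices of polytopes in a fixed dimension, Theorem A and the second part of Theorem~\ref{thm:local} lose only a constant factor. In general they lose a factor of $O(r)$, while the examples in \cite{Moi} force a factor of only $4/3$ for certificates. It remains open whether a constant factor is enough for every matrix.

\end{document}
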